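# Michael's problem via Fatou–Bieberbach domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every character on a commutative Fréchet algebra is continuous, answering Michael's question of 1952. The proof applies to every commutative complete metrizable algebra with a continuous entire functional calculus, whether or not it is locally convex. We also show that, under the continuum hypothesis, some commutative complete metrizable locally convex algebra has a discontinuous character.

## 1. Introduction

Algebras are complex. A *character* is a nonzero multiplicative linear functional. An *F-algebra* is a complete metrizable topological algebra with jointly continuous multiplication. A *$B_0$-algebra* is a locally convex F-algebra. A *Fréchet algebra* is an F-algebra that is *locally m-convex*, that is, its topology is given by submultiplicative seminorms.

Michael [17] asked two questions, which are said to go back to Mazur (see [14]).

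1. Is every character on a commutative Fréchet algebra continuous?
2. Is every character on a complete commutative locally m-convex algebra bounded on bounded sets?

### Previous results

Arens [1] answered the first question positively for topologically finitely generated algebras, and Żelazko [21] did so for algebras with countable maximal ideal space. Dixon and Fremlin [5] proved that the two questions are equivalent. Clayton [2] and Dales, Patel and Read [3] reduced them to particular test algebras.

Dixon and Esterle [4] discovered the link with Fatou–Bieberbach domains. They showed that the answer is positive if some inverse system of entire maps $\mathbb C^{p_{n+1}}\to\mathbb C^{p_n}$ has empty limit. For $B_0$-algebras, continuity is known in special cases, such as unital algebras with an orthogonal basis [6]. We know of no earlier counterexample in that class.

Positive solutions have been announced in [16, 18, 19]. The problem is nevertheless listed as open in Esterle's survey [7] and, in March 2026, in [13]. The proof in the October 2026 preprint [19] invokes its Lemma 2.3, which identifies the Banach algebras $\ell^1((\mathbb Z^+)^{<\omega})$ and $\ell^1(\mathbb Z^+)$. These are not isomorphic, since their character spaces are an infinite polydisc and a disc. We use nothing from these announcements.

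### New results

A commutative unital F-algebra $A$ *has an entire calculus* if, for every $m$, polynomial evaluation extends to a continuous map
$$\mathcal O(\mathbb C^m)\times A^m\to A,\qquad (h,x)\mapsto h(x).$$

**Theorem A.** *Every character on a commutative unital F-algebra with an entire calculus is continuous. In particular, every character on a commutative Fréchet algebra is continuous. The same holds for commutative F-algebras whose topology is given by submultiplicative $r$-homogeneous seminorms, where $r\in(0,1]$ may depend on the seminorm.*

Both of Michael's questions therefore have positive answers (see Corollary 3). Our second theorem shows that Theorem A cannot be extended in ZFC to all commutative F-algebras, or even to the locally convex ones.

**Theorem B.** *Assume the continuum hypothesis. There is a commutative unital $B_0$-algebra that has a discontinuous character and whose continuous characters separate points.*

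Theorem A is proved in ZFC. Its non-locally-convex case and Theorem B also go beyond the statements announced for Fréchet algebras. We do not treat noncommutative algebras, and we do not know whether Theorem B holds in ZFC.

### The idea

He, Tang and Zhang [10] solved a problem of Rubel by trapping an attracting basin in a prescribed region and parametrizing it by $\mathbb C^2$. This gives a pair of entire functions obeying a constraint that Liouville's theorem forbids for a single function. For instance, their Hénon basin misses the closed unit ball about $(0,10)$.

Our construction is similar in that it avoids larger and larger balls. It relies, through the Oka property of ball complements, on holomorphic families of basins avoiding a ball, which were constructed by Kusakabe [15] and by Forstnerič and Wold [9].

The new step is to avoid the $n$-th ball on the $n$-th member of a flag of affine subspaces of finite *codimension*. We thus bypass the inverse system sought by Dixon and Esterle, whose existence we do not decide.

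Throughout, $E=\bigcup_{m\ge1}\mathbb C^m$ is the space of finitely supported sequences. A map on $E$ is *entire* if it is holomorphic on each $\mathbb C^m$. Put
$$V_0=E,\qquad V_n=\{z\in E: z_1=\dots=z_n=1\}.$$

## 2. An entire map that escapes along a flag

Let $Y_n=\{w\in\mathbb C^2:|w|>n\}$ for $n\ge1$, and let $Y_0=\mathbb C^2$.

The families of basins just mentioned show that $Y_n$ is an Oka manifold [15, Corollary 1.3], [9, Theorems 1.1 and 1.2]. The Oka principle with interpolation [8, Theorem 5.4.4] then gives the following statement.

> **(O)** Let $Z\subset\mathbb C^N$ be a closed analytic subset, and let $g:\mathbb C^N\to Y_n$ be continuous with $g|_Z$ holomorphic. Then some holomorphic map $\mathbb C^N\to Y_n$ agrees with $g$ on $Z$.

**Proposition 1.** *There is an entire map $f=(f_1,f_2):E\to\mathbb C^2$ such that $|f|>n$ on $V_n$ for every $n\ge1$.*

*Proof.* Put $f=(2,0)$ on $\mathbb C^1$. Suppose $f$ is defined and holomorphic on $\mathbb C^m$, with $f(V_n\cap\mathbb C^m)\subset Y_n$ for $n\le m$. Put $L_n=V_n\cap\mathbb C^{m+1}$.

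We construct holomorphic maps $g_n:L_n\to Y_n$ for $n=m+1,m,\dots,0$ such that
$$g_n=g_{n+1}\ \text{ on }L_{n+1},\qquad g_n=f\ \text{ on }V_n\cap\mathbb C^m\qquad(n\le m).\tag{1}$$

The set $L_{m+1}$ is a point. Send it anywhere in $Y_{m+1}$.

The set $L_m$ is a line, on which (1) prescribes values in $Y_m$ at two distinct points. Since $Y_m$ is path connected, these values extend to a continuous map $L_m\to Y_m$. Now (O) gives $g_m$.

Let $n<m$. On $L_n$ use the coordinates $s=z_{n+1}-1$, $t=z_{m+1}$, and the remaining free coordinates $w$. Condition (1) prescribes a map $g$ on $Z=\{s=0\}\cup\{t=0\}$. The two prescriptions agree on $\{s=t=0\}=V_{n+1}\cap\mathbb C^m$, and both take values in $Y_n$. The map $g$ is holomorphic on $Z$, because it is the restriction of
$$g(s,0,w)+g(0,t,w)-g(0,0,w).$$

For $n=0$, take this formula as $g_0$. For $n\ge1$, retract $L_n$ continuously onto $Z$ by decreasing both $|s|$ and $|t|$ by $\min(|s|,|t|)$, keeping their arguments fixed. Composing $g$ with this retraction gives a continuous extension $L_n\to Y_n$, and (O) gives $g_n$.

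Finally, extend $f$ to $\mathbb C^{m+1}$ by $g_0$. By (1) it equals $g_n$ on $L_n$, which completes the induction. ∎

The next lemma expresses the avoidance of a ball as an algebraic identity. Let $U_n=\{\lambda\in\mathbb C^2:|\lambda|<n\}$.

**Lemma 2.** *For each $n\ge1$ there are functions $u_{n,1},\dots,u_{n,n+2}$ on $U_n\times E$, holomorphic on each $U_n\times\mathbb C^m$, such that*
$$\sum_{i=1}^2\bigl(f_i(z)-\lambda_i\bigr)u_{n,i}(\lambda,z)+\sum_{j=1}^n(z_j-1)\,u_{n,j+2}(\lambda,z)=1.\tag{2}$$

*Proof.* By Proposition 1, the tuple
$$G=(f_1-\lambda_1,\ f_2-\lambda_2,\ z_1-1,\dots,z_n-1)$$
has no zero on $U_n\times E$. By Cartan's Theorem B, there is a holomorphic tuple $v^m$ on $U_n\times\mathbb C^m$ with $G\cdot v^m=1$.

Put $u^1=v^1$. Given $u^m$, regard it as independent of $z_{m+1}$ and set
$$u^{m+1}=u^m+(1-G\cdot u^m)\,v^{m+1}.$$
Then $G\cdot u^{m+1}=1$, and $u^{m+1}=u^m$ on $U_n\times\mathbb C^m$. These tuples together define the required functions. ∎

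## 3. Proof of Theorem A

Let $A$ have an entire calculus, and let $\varrho$ be a complete metric defining its topology. Polynomials are dense in $\mathcal O(\mathbb C^m)$. Hence $h\mapsto h(x)$ is a unital homomorphism, and
$$h(x_1,\dots,x_{m-1},0)=(h|_{\mathbb C^{m-1}})(x_1,\dots,x_{m-1}).$$
For $h$ entire on $E$, we write $h(x_1,\dots,x_m)$ for $(h|_{\mathbb C^m})(x_1,\dots,x_m)$.

Suppose $\chi$ is a discontinuous character. Its kernel is dense, so $\chi^{-1}(1)$ is dense as well. Let
$$\mathcal C_m=\{f_1,f_2\}\cup\{u_{n,i}(\lambda,\cdot):\ n\le m,\ i\le n+2,\ |\lambda|\le n-1\}.$$
The restrictions of these functions to $\mathbb C^m$ form a compact subset of $\mathcal O(\mathbb C^m)$.

Put $x_1=1$. By this compactness and the continuity of the calculus, we can successively choose $x_m\in\chi^{-1}(1)$ so close to $0$ that
$$\varrho\bigl(h(x_1,\dots,x_m),\,h(x_1,\dots,x_{m-1})\bigr)<2^{-m}\qquad\text{for all }h\in\mathcal C_m.$$
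The families $\mathcal C_m$ increase, so
$$[h]=\lim_{m\to\infty}h(x_1,\dots,x_m)$$
exists for every $h\in\bigcup_m\mathcal C_m$.

Now take $\lambda=(\chi([f_1]),\chi([f_2]))$ and an integer $n\ge|\lambda|+1$. Evaluate (2) at $(x_1,\dots,x_m)$ and let $m\to\infty$. This gives
$$\sum_{i=1}^2\bigl([f_i]-\lambda_i\bigr)[u_{n,i}(\lambda,\cdot)]+\sum_{j=1}^n(x_j-1)[u_{n,j+2}(\lambda,\cdot)]=1.$$
Every term on the left lies in $\ker\chi$. Applying $\chi$ gives $0=1$, a contradiction.

It remains to check the special cases. Suppose the topology of $A$ is given by submultiplicative $r$-homogeneous seminorms $q$; Fréchet algebras have $r=1$. If necessary, adjoin a unit, put $q(c+x)=|c|^r+q(x)$, and extend the character. For $h=\sum c_\alpha z^\alpha$ and $\alpha\neq0$ we have
$$q(c_\alpha x^\alpha)\le|c_\alpha|^r\prod_i q(x_i)^{\alpha_i}.$$
By Cauchy's estimates, $\sum c_\alpha x^\alpha$ converges in each $q$, locally uniformly in $(h,x)$. So $A$ has an entire calculus. ∎

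The following deductions are standard; compare [2, 5].

**Corollary 3.**

(a) *Every character on a sequentially complete commutative locally m-convex algebra is bounded on bounded sets.*

(b) *Let $A$ and $B$ be commutative Fréchet algebras, and suppose the characters of $B$ separate points. Then every homomorphism $A\to B$ is continuous.*

*Proof.* (a) We may assume the algebra is unital. Let $\mathcal U$ be the Fréchet algebra of series $\sum c_\alpha X^\alpha$ in commuting variables $X_1,X_2,\dots$ with $\sum|c_\alpha|k^{|\alpha|}<\infty$ for all $k$. A bounded sequence $(y_j)$ defines a homomorphism $\pi$ on $\mathcal U$ by substituting $y_j$ for $X_j$. By Theorem A, $\chi\circ\pi$ is continuous. Since $(X_j)$ is bounded in $\mathcal U$, the sequence $\chi(y_j)$ is bounded.

(b) Let $\phi:A\to B$ be a homomorphism. For each character $\chi$ of $B$, both $\chi$ and $\chi\circ\phi$ are continuous. Hence $\phi$ has closed graph. ∎

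## 4. Proof of Theorem B

We use entire functions of very slow growth. Their level sets turn out to satisfy a Lefschetz-type property (Lemma 6). This lets us assign values to the functions one at a time.

### 4.1. The algebra

Put $R_0=1$ and $R_k=\exp\exp\exp k$ for $k\ge1$. Define
$$p(z)=1+\sum_{k\ge0}\log\bigl(1+|z|^2/R_k^2\bigr).$$
On each $\mathbb C^m$ this function is smooth, plurisubharmonic and Lipschitz. Also $p\ge1+\log(1+|z|^2)$, the ratio $p/\log|z|$ tends to infinity with $|z|$, and
$$p(z)\le7k\log R_k\qquad(|z|\le R_k,\ k\ge1).\tag{3}$$

Let $\mathcal A_m$ be the algebra of $h\in\mathcal O(\mathbb C^m)$ with $|h|\le e^{Cp}$ for some $C$. It is closed under differentiation. Let $\mathcal A$ be the algebra of functions on $E$ whose restriction to each $\mathbb C^m$ lies in $\mathcal A_m$. Our example is
$$S=\Bigl\{h\in\mathcal A:\ \|h\|_m:=\sup_{\mathbb C^m}|h|e^{-p/m}<\infty\ \text{ for all }m\Bigr\}.$$

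The space $S$ is complete and $\|gh\|_m\le\|g\|_{2m}\|h\|_{2m}$, so $S$ is a $B_0$-algebra. Point evaluations are continuous and separate its elements. The coordinate functions $z_j$ belong to $S$ and tend to $0$, because $\|z_j\|_m=0$ for $j>m$.

It therefore suffices to construct a character $\chi$ of $\mathcal A$ with $\chi(z_j)=1$ for all $j$.

In §§4.2–4.4 the dimension $m$ is fixed, and $C$ denotes constants that may change from line to line. We use three known results.

* **(H1)** [11, Theorem 4.4.2]. If $\varphi$ is plurisubharmonic on $\mathbb C^m$ and $\omega$ is a $\bar\partial$-closed $(0,1)$-form with $\int|\omega|^2e^{-\varphi}<\infty$, then $\bar\partial u=\omega$ has a solution with $\int|u|^2e^{-\varphi}(1+|z|^2)^{-2}<\infty$.
* **(H2)** [12, Theorem 1]. If $h_1,\dots,h_N\in\mathcal A_m$ and $\sum|h_i|\ge e^{-Cp}$, then the $h_i$ generate the unit ideal of $\mathcal A_m$.
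* **(Y)** [20, Chapter 4]. Let $q$ be a real polynomial of degree at most $D$ on $\mathbb R^N$, and let $B$ be a ball of radius at most $1$. Then $B\cap\{q\le0\}$ has at most $C(N,D)$ components. Any two points of one component are joined within it by a path of length at most $C(N,D)$.

### 4.2. Generic level sets

Call $a=(a_1,\dots,a_s)\in\mathcal A_m^s$ *regular* if, for some $C$,
$$|a|+|da_1\wedge\dots\wedge da_s|\ge e^{-Cp}\quad\text{on }\mathbb C^m.$$
Its zero set $Z(a)$ is then a closed submanifold, possibly empty.

**Lemma 4.** *If $a$ is regular and $b\in\mathcal A_m$, then $(a,b-\mu)$ is regular for almost every $\mu\in\mathbb C$.*

*Proof.* We first prove a case of Yomdin's quantitative Sard theorem. Let $h$ be holomorphic with $|h|\le1$ on a ball of radius $3$ in $\mathbb C^d$, and let $0<\delta<1$. Consider the set of $\mu$ such that $|h-\mu|+|dh|\le\delta$ at some point of the concentric unit ball. We claim its area is at most $C\delta$, with $C=C(d)$.

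Cover the unit ball by $C/\delta$ balls of radius $\delta^{1/(2d)}$ centred in it. On each, the Taylor polynomial $q$ of degree $2d$ satisfies $|h-q|+|dh-dq|\le C\delta$. By (Y), applied to $\{|dq|^2\le C\delta^2\}$, the values $\mu$ arising from this small ball lie in $C$ discs of radius $C\delta$. Summing the areas proves the claim.

Now fix a large $L$ and put $\delta_k=e^{-Lk}$. The constants below are independent of $k$ and $L$. Let $N_k$ be the set of $\mu$ for which some $z$ with $p(z)\le k$ satisfies
$$|a|+|b-\mu|+|da_1\wedge\dots\wedge da_s\wedge db|\le\delta_k.$$
At such a point, regularity gives $|da_1\wedge\dots\wedge da_s|\ge e^{-Ck}$. Projecting $db$ orthogonally onto the span of the $da_i$, we find $\lambda\in\mathbb C^s$ with
$$|\lambda|\le e^{Ck},\qquad |db+\lambda\cdot da|\le e^{Ck}\delta_k.$$
So the function $H(z,\lambda)=b(z)+\lambda\cdot a(z)$ satisfies $|H-\mu|+|dH|\le e^{Ck}\delta_k$ at $(z,\lambda)$.

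All such points $(z,\lambda)$ lie in $e^{Ck}$ unit balls, and $|H|\le e^{Ck}$ on the concentric balls of radius $3$. Applying the claim to $e^{-Ck}H$ gives $\operatorname{area}N_k\le e^{C'k}\delta_k$.

Take $L>C'$. By Borel–Cantelli, almost every $\mu$ lies outside $N_k$ for all $k\ge k_0(\mu)$. Taking $k=\max(k_0,\lceil p(z)\rceil)$ at each point $z$ shows that $(a,b-\mu)$ is regular. ∎

### 4.3. Separating components

**Lemma 5.** *Let $W'\subset W$ be components of $Z(a')$ and $Z(a)$ respectively. Suppose that $a$, $a'$, $(a,b-\mu)$ and $(a',b-\mu)$ are regular. If a component $X$ of $W\cap\{b=\mu\}$ misses $W'$, then some $F\in\mathcal A_m$ equals $0$ on $W'$ and $1$ on $X$.*

*Proof.* **Step 1: local structure.** Let $c\in\mathcal A_m^s$ be any regular tuple. There are constants $C_0$ and $K>2C_0+2$ such that every point $z$ of $O=\{|c|<2e^{-Kp}\}$ satisfies:

(i) $\operatorname{dist}(z,Z(c))\le e^{C_0p(z)}|c(z)|$;

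(ii) the ball $B(z,e^{-C_0p(z)})$ meets exactly one component of $Z(c)$.

Indeed, for large $K$, the map $dc(z)$ is surjective with least singular value at least $e^{-Cp(z)}$. The first and second derivatives of $c$ are at most $e^{Cp(z)}$ on $B(z,1)$. Complete $c$ by orthonormal linear coordinates along $\ker dc(z)$.

By the quantitative inverse function theorem, the resulting map sends a neighbourhood of $B(z,e^{-C_0p(z)})$ biholomorphically onto a ball of radius $e^{-Cp(z)}$ about the image of $z$. Its inverse has Lipschitz constant at most $e^{C_0p(z)}$. For large $K$, the set $Z(c)$ corresponds to a nonempty affine slice of this ball. This gives (i) and (ii).

**Step 2: indicator functions.** For each component $M$ of $Z(c)$ we construct $e_M\in\mathcal A_m$ equal to $1$ on $M$ and $0$ on $Z(c)\setminus M$.

For $z\in O$, put $\iota(z)=1$ if the component in (ii) is $M$, and $\iota(z)=0$ otherwise. This function is locally constant. Let $\beta$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\psi=\iota\,\beta(|c|^2e^{2Kp})$ on $O$, and $\psi=0$ elsewhere.

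Then $\psi$ is smooth, $|\bar\partial\psi|\le e^{Cp}$, and $|c|\ge e^{-Kp}$ on the support of $\bar\partial\psi$. By (H1) with $\varphi=2s\log|c|+Cp$, we can solve $\bar\partial u=\bar\partial\psi$ with
$$\int|u|^2|c|^{-2s}e^{-C'p}<\infty.$$
The function $e_M=\psi-u$ is entire, and it lies in $\mathcal A_m$ by the mean value inequality. Since $|c|^{-2s}$ is not integrable near any point of $Z(c)$, the smooth function $u$ vanishes on $Z(c)$. So $e_M$ has the required values.

**Step 3: separation.** Take $e_{W'}$ for the tuple $a'$, and $e_X$ for the tuple $(a,b-\mu)$. We claim that, for large $L$,
$$|a'|+|1-e_{W'}|+|b-\mu|+|1-e_X|\ge e^{-Lp}.$$
Suppose this fails at $z$. By (i), there is $\zeta\in Z(a',b-\mu)$ so close to $z$ that $e_{W'}(\zeta)\ne0$ and $e_X(\zeta)\ne0$. The first condition gives $\zeta\in W'\subset W$. Hence $\zeta\in Z(a,b-\mu)$, and the second gives $\zeta\in X$. This contradicts $X\cap W'=\emptyset$.

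By (H2) we can write $1=F+F'$, with $F$ in the ideal $(a',1-e_{W'})$ and $F'$ in the ideal $(b-\mu,1-e_X)$. This $F$ has the required values. ∎

### 4.4. A Lefschetz property

This is the only place where the slow growth of $p$ is used.

**Lemma 6.** *Let $W'\subset W$ be components of zero sets of regular tuples, and let $b\in\mathcal A_m$ be nonconstant on $W'$. For almost every $\mu$, every component of $W\cap\{b=\mu\}$ meets $W'$.*

*Proof.* Let $d=\dim W$. If $d=1$ then $W=W'$, so assume $d\ge2$.

For $t\in W$, let $X_t$ be the component of $W\cap\{b=b(t)\}$ containing $t$. Let $P$ be the set of $t$ for which some $F_t\in\mathcal A_m$ equals $0$ on $W'$ and $1$ on $X_t$.

Suppose the lemma fails. By Lemmas 4 and 5, $P$ contains a component of the fibre over each point of a non-null set of regular values of $b|_W$. By Fubini's theorem, $P$ is not a null set in $W$.

**Step 1: a family of pieces of fibres.** Choose a bounded holomorphic disc $\sigma:\mathbb D\to W'$ with $(b\circ\sigma)'(0)\ne0$, and put $t_0=\sigma(0)$. Choose a connected open set $T\Subset W$ containing $t_0$ such that $P\cap T$ is not null.

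Since $W$ is Stein, it has holomorphic vector fields $\eta_1,\dots,\eta_d$ that form a basis at $t_0$, with $(\eta_1b)(t_0)\neq0$. The fields
$$(\eta_1b)\eta_i-(\eta_ib)\eta_1\qquad(2\le i\le d)$$
annihilate $b$ and span $\ker d(b|_W)$ at $t_0$. Composing their flows gives a bounded holomorphic map $\gamma:T\times B\to W$, where $B$ is a small ball about $0$ in $\mathbb C^{d-1}$. It satisfies $\gamma(t,0)=t$ and $\gamma(t,B)\subset X_t$.

The maps $\gamma(t_0,\cdot)$ and $\sigma$ meet transversally in $W$ at $t_0$. Hence $t_0$ has a compact neighbourhood $Q\subset T$ such that
$$\gamma(t,\tfrac12B)\cap\sigma(\tfrac12\mathbb D)\ne\emptyset\qquad(t\in Q).\tag{4}$$

**Step 2: restriction operators.** Put $\varepsilon_\alpha=R_k^{-|\alpha|/4}$, where $k=\lfloor\sqrt{|\alpha|}\rfloor$. Let $\mathcal K$ be the Hilbert space of entire functions with orthonormal basis $\varepsilon_\alpha z^\alpha$.

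If $\sum c_\alpha z^\alpha\in\mathcal A_m$, then (3) and Cauchy's estimates give, for large $|\alpha|$,
$$|c_\alpha|\le R_k^{Ck}(\sqrt m/R_k)^{|\alpha|}\le\varepsilon_\alpha^2.$$
Thus $\mathcal A_m\subset\mathcal K$.

Let $\mathcal H$ be the direct sum of the Bergman spaces of $\mathbb D$ and $B$. Define $\Lambda_t:\mathcal K\to\mathcal H$ by
$$\Lambda_tF=c_0\bigl(F\circ\sigma,\ F\circ\gamma(t,\cdot)\bigr),$$
with $c_0>0$ so small that $\|\Lambda_t\|\le1$ on $T$. These operators are compact and depend holomorphically on $t$.

For fixed $\rho$ and large $k$, we have $\sum_{|\alpha|\ge k^2}\varepsilon_\alpha\rho^{|\alpha|}\le1/R_k$. There are at most $k^{2m}$ monomials of degree less than $k^2$. So the singular values $\nu_1(t)\ge\nu_2(t)\ge\cdots$ of $\Lambda_t$ satisfy
$$\nu_{k^{2m}+1}(t)\le C/R_k\qquad(t\in T,\ k\text{ large}).\tag{5}$$

**Step 3: exterior powers.** Let $v\in\mathcal H$ be a unit vector proportional to $(0,1)$. On Hilbert exterior powers, consider the operator norms
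$$D_j(t)=\|{\textstyle\bigwedge^j}\Lambda_t\|=\nu_1(t)\cdots\nu_j(t),\qquad J_j(t)=\|v\wedge{\textstyle\bigwedge^j}\Lambda_t\|.$$
Both are continuous and at most $1$. Their logarithms are plurisubharmonic or identically $-\infty$.

If $t\in P\cap T$, then $v=\Lambda_tG$ for a multiple $G$ of $F_t$. Hence $J_j(t)\le\|G\|D_{j+1}(t)$ for all $j$. For each integer $M$, the set where $J_j\le MD_{j+1}$ for all $j$ is closed in $T$, and these sets cover $P\cap T$. So there are $M$ and a compact set $P_0\subset T$ of positive measure with
$$J_j\le MD_{j+1}\quad\text{on }P_0,\text{ for all }j.\tag{6}$$

If $t\in Q$, then (4) gives a difference of two point evaluations that annihilates the range of $\Lambda_t$. This functional has uniformly bounded norm and takes a fixed nonzero value at $v$. So $v$ has distance at least some $\kappa>0$ from that range, and
$$J_j\ge\kappa D_j\quad\text{on }Q,\text{ for all }j.\tag{7}$$

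**Step 4: the contradiction.** There is $\theta\in(0,1]$ such that every plurisubharmonic $u\le0$ on $T$ satisfies
$$\sup_Qu\le\theta\sup_{P_0}u,\qquad \sup_{P_0}u\le\theta\sup_Qu.\tag{8}$$
Indeed, since $T$ is connected, those $u$ with $\sup_Qu=-1$ form a bounded set in $L^1_{\rm loc}(T)$. Their averages over $P_0$ are therefore bounded below. Scaling gives the first inequality, and the second follows by exchanging $P_0$ and $Q$.

Put $d_j=\sup_{P_0}D_j$. Then $d_1>0$, since $\Lambda_t1\ne0$. By (6)–(8),
$$d_j^{1/\theta}\le\sup_QD_j\le\kappa^{-1}\sup_QJ_j\le\kappa^{-1}(Md_{j+1})^\theta.$$
Hence every $d_j$ is positive, and
$$\log(1/d_{j+1})\le\theta^{-2}\log(1/d_j)+C.$$
It follows that $\log(1/d_j)\le e^{Cj}$. But for $j=k^{2m}+1$, estimate (5) gives $\log(1/d_j)\ge\exp\exp k-C$. These bounds are incompatible for large $k$. ∎

### 4.5. Construction of the character

Say that two points of a set $Z\subset E$ lie in the same *component* of $Z$ if they lie in one connected component of $Z\cap\mathbb C^m$ for some $m$. A *leaf* is a component of the zero set of a tuple $a\in\mathcal A^s$ that is regular on every $\mathbb C^m$. Each $V_n$ is a leaf, defined by $(z_1-1,\dots,z_n-1)$.

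**Lemma 7.** *Let $W'\subset W$ be leaves, and let $b\in\mathcal A$ be nonconstant on $W'$. For almost every $\mu$, each component of $W\cap\{b=\mu\}$ is a leaf and contains a component of $W'\cap\{b=\mu\}$.*

*Proof.* The first assertion follows by applying Lemma 4 for every $m$.

For the second, fix $t_0\in W'$. For large $m$, let $W_m$ and $W'_m$ be the connected components of $W\cap\mathbb C^m$ and $W'\cap\mathbb C^m$ containing $t_0$. They increase to $W$ and $W'$, so $b$ is nonconstant on $W'_m$ for large $m$. Apply Lemma 6 to all these pairs $W'_m\subset W_m$, and discard the countably many null sets of values $\mu$.

Any component $X$ of $W\cap\{b=\mu\}$ contains a component of $W_m\cap\{b=\mu\}$ for all large $m$. So $X$ meets $W'$, and it therefore contains a component of $W'\cap\{b=\mu\}$. ∎

The algebra $\mathcal A$ has the cardinality of the continuum. By the continuum hypothesis, we can write $\mathcal A=\{b_\alpha:\alpha<\omega_1\}$.

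We construct an increasing chain of countable families $\mathcal D_\alpha$ of leaves. Each family will be directed downwards by inclusion, and $b_\alpha$ will be constant on some member of $\mathcal D_{\alpha+1}$. Start with $\mathcal D_0=\{V_n:n\ge1\}$, and take unions at limit ordinals.

Given $\mathcal D_\alpha$, choose a sequence $W^1\supset W^2\supset\cdots$ in it such that every member contains some $W^n$. If $b_\alpha$ is constant on some $W^n$, put $\mathcal D_{\alpha+1}=\mathcal D_\alpha$.

Otherwise $b_\alpha(W^1)$ has nonempty interior. Choose $\mu\in b_\alpha(W^1)$ for which Lemma 7 holds for every pair $W^{n+1}\subset W^n$. We obtain leaves $X^1\supset X^2\supset\cdots$, where $X^n$ is a component of $W^n\cap\{b_\alpha=\mu\}$. Put
$$\mathcal D_{\alpha+1}=\mathcal D_\alpha\cup\{X^n:n\ge1\}.$$
This family is countable. It is directed because every member contains some $X^n$.

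The union $\mathcal D=\bigcup_{\alpha<\omega_1}\mathcal D_\alpha$ is a downward directed family of nonempty sets, and every $b\in\mathcal A$ is constant on one of them. Let $\chi(b)$ be that constant. By directedness, $\chi$ is well defined, linear, multiplicative and unital.

Since $V_j\in\mathcal D$, we have $\chi(z_j)=1$ for every $j$. As $z_j\to0$ in $S$, the character $\chi|_S$ is discontinuous. This proves Theorem B. ∎
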